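\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Involutions, lenses and optimal systolic inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a Riemannian surface with a conformal involution, we bound its
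systolic ratio in terms of the number of fixed points and the genus of
the quotient. The bound is optimal in infinitely many genera. For
bielliptic surfaces of every genus $g\ge17$, the best constant is
$(\pi+4/\sqrt3)/(2g-2)$. For hyperelliptic surfaces we obtain the best
constant in genus $2$ and $5$, and its exact asymptotics in large
genus, both for orientable surfaces and for Klein surfaces. The
extremal metrics are built from equilateral triangles and Eaton
lenses. The idea is to construct families of closed curves in every
conformal class by deforming the systolic geodesics of these metrics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The systole of a closed Riemannian surface is the length of its
shortest noncontractible loop, and its systolic ratio is
$\SR=\sys^2/\area$. The subject began with the following result (see
\cite{Pu}).

\begin{theorem}[Loewner]
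Every metric on the torus satisfies $\SR\le2/\sqrt3$, with equality
for the flat hexagonal torus.
\end{theorem}

Pu \cite{Pu} and Bavard \cite{Bav} found the best constants for the
projective plane and the Klein bottle. The recent account \cite{KS26}
lists these three as the only closed surfaces for which the best
constant is known. Among nonpositively curved metrics, Katz and
Sabourau solved the problem in genus $2$ \cite{KS06b} and on Dyck's
surface \cite{KS15}. Without a curvature assumption, one has Gromov's
bound $\SR\le\frac43$ and the estimate $\SR=O(\log^2g/g)$ in genus $g$
\cite{Gr,KS05}. The conjecture that Loewner's bound holds in every
positive genus has now been settled by the work of Chodosh and Vikman
\cite{CV}; see Li \cite{Li}.

Stronger estimates hold when the conformal class has a symmetry. Katz
and Sabourau proved that $\SR\le4/(g+1)$ in every hyperelliptic
conformal class of genus $g$ \cite{KS06a}. They also proved that
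$\SR\le8/(n+2)$ for a hyperelliptic Klein surface $n\RP^2$ with
$n\ge4$, that is, one whose orientable double cover is hyperelliptic
\cite{KS12}. Our aim is to replace these estimates by optimal ones.

Put $\kappa=6\pi-8\sqrt3$. Let $\Phi$ be the continuous function which
is affine on $(-\infty,5]$ and on $[5,\infty)$ and satisfies
$\Phi(d)=2\pi-\kappa/d$ for $d=4,5,6$. It is concave and increasing,
and
\[
\Phi(4)=\frac\pi2+2\sqrt3,\qquad
\Phi(5)=\frac{4\pi+8\sqrt3}5,\qquad
\Phi(6)=\pi+\frac4{\sqrt3}.
\]

\begin{theorem}\label{main}
Let $\Sigma$ be a closed orientable Riemannian surface of genus at
least $2$. Let $J$ be an orientation-preserving conformal involution
of $\Sigma$ with $n>0$ fixed points, and let $\chi$ be the Euler
characteristic of $\Sigma/J$. Then
\begin{equation}\label{mainineq}
\SR(\Sigma)\le\frac1n\,\Phi\Bigl(6-\frac{6\chi}n\Bigr).
\end{equation}
The bound is optimal when $\Sigma/J$ is a sphere and $n=6$ or $12$,
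and when $\Sigma/J$ is a torus and $n$ is any even number $\ge32$.
\end{theorem}

The involution need not be an isometry. In the optimal cases, equality
holds for an explicit continuous, piecewise smooth metric, which is a
uniform limit of smooth $J$-invariant ones. A surface is called
\emph{bielliptic} if it has a conformal involution whose quotient is a
torus.

\begin{corollary}\label{biell}
For every $g\ge17$, the optimal systolic inequality for bielliptic
surfaces of genus $g$ is
\[
\sys^2\le\frac{\pi+4/\sqrt3}{2g-2}\,\area.
\]
\end{corollary}

\begin{theorem}\label{hyp}
Every metric in a hyperelliptic conformal class of genus $g\ge2$
satisfies
\[
\SR\le\frac1{2g+2}\,\Phi\Bigl(\frac{6g}{g+1}\Bigr).
\]
The supremum of $\SR$ over such metrics equals $(\pi+4\sqrt3)/12$ for
$g=2$ and $(\pi+2\sqrt3)/15$ for $g=5$. As $g\to\infty$, it equals
\[
\Bigl(\frac\pi2+\frac2{\sqrt3}\Bigr)\frac1g+O(g^{-3/2}).
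\]
\end{theorem}

Every conformal class of genus $2$ is hyperelliptic, so in that genus
the statement covers all Riemannian metrics.

\begin{theorem}\label{klein}
Every hyperelliptic Klein surface $n\RP^2$ with $n\ge3$ satisfies
$\SR\le\Phi(6-6/n)/n$. The supremum of $\SR$ over such surfaces is
$(\pi+4/\sqrt3)/n+O(n^{-3/2})$.
\end{theorem}

This improves the bound of \cite{KS12} for all $n\ge4$. It gives
nothing new for Dyck's surface $3\RP^2$, whose best constant we do not
determine. Nor do we address the uniqueness of the extremal metrics.

The proof combines several known ideas. Bounding area from below by
means of weighted families of curves is the classical length--area
method \cite{Ahl}; we use the form given by the dual program of
Headrick and Zwiebach \cite{HZ}. Calabi \cite{Cal} described extremal
metrics in terms of crossing bands of systolic geodesics. Naseer and
Zwiebach \cite{NZ} observed numerically that many such bands cross in
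a positively curved cap. Our caps are the generalized Eaton lenses of
geometrical optics \cite{Eat,ST}, and the final averaging over cells
follows the packing arguments of Fejes T\'oth \cite{FT}. The main task
is to pass from the symmetric examples to all conformal classes. For
this we build a family of models which stays continuous when the cell
decomposition changes, and apply a degree argument.

Recent related work includes Ikonen, Marti and Vikman \cite{IMV} on
metric surfaces, and the solution \cite{SC} of Strebel's problem for
two crossing bands on the Swiss cross.

Section~\ref{review} collects the conformal tools, and
Section~\ref{lenses} describes the lenses. In Section~\ref{reduction}
we reduce \eqref{mainineq} to an estimate for a single cell, which is
proved in Section~\ref{cost}. The extremal surfaces are constructed in
Section~\ref{extremal}, and Section~\ref{other} treats large genus and
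Klein surfaces.

\section{Review of conformal information}\label{review}

Let $\Sigma$ and $J$ be as in Theorem~\ref{main}, and put
$\bar d=6-6\chi/n$. Let $\TT$ be the Teichm\"uller space of
$S=\Sigma/J$, with the $n$ branch points marked. We use the following
theorem of Strebel, Harer, Mumford and Thurston; see \cite{Str,Mon}.

\begin{theorem}\label{strebel}
Every $Y\in\TT$ carries a unique quadratic differential, holomorphic
apart from double poles at the marked points, whose critical graph
cuts $Y$ into $n$ punctured disks foliated by closed trajectories of
length~$1$. It depends continuously on $Y$. Taking the critical graph
gives a homeomorphism from $\TT$ onto the space of marked metric
ribbon graphs with valences $\ge3$ and all perimeters equal to $1$.
\end{theorem}

The lift of the graph cuts $\Sigma$ into $n$ disks $\{|u|<1\}$,
centered at the fixed points, on which $J(u)=-u$. A \emph{side} of a
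face is an occurrence of an edge $e$ in its boundary. If $e$ has
length $l_e$, the side appears on the circle $|u|=1$ as two opposite
arcs of length $\pi l_e$.

Every face has at least two sides. Otherwise its boundary would be a
single edge of length $1$, which would also be the whole boundary of
the adjacent face, and the graph would be a circle. We can make the
graph trivalent by inserting edges of length zero. By Euler's formula,
the faces then have $n\bar d$ sides in total.

\begin{lemma}\label{onto}
Suppose that each $Y\in\TT$ carries a Beltrami coefficient $\nu_Y$,
with $\sup_Y\|\nu_Y\|_\infty<1$. Suppose that $Y_i\to Y$ implies
$\nu_{Y_i}\to\nu_Y$ almost everywhere in the disk coordinates. Then
every point of $\TT$ is obtained by deforming some $Y$ by $\nu_Y$.
\end{lemma}

\begin{proof}
Let $\Theta_t(Y)$ be the deformation of $Y$ by $t\nu_Y$, for
$0\le t\le1$. If $Y_i\to Y$, the Teichm\"uller maps $Y\to Y_i$ have
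dilatation tending to~$1$, and they converge to the identity in
suitably rotated disk coordinates. The pullbacks of the deformed
structures therefore converge in measure, with bounded dilatation.
Hence $\Theta$ is continuous. It moves points a bounded distance in
the Teichm\"uller metric, which is proper, so it is a proper homotopy.
Since $\TT$ is homeomorphic to a Euclidean space, $\Theta_1$ has
degree one and is onto.
\end{proof}

For covectors $\xi_1,\dots,\xi_N$ at a point of a surface, define the
area density
\[
\PP(\xi_1,\dots,\xi_N)=\inf_\GG\Bigl(\sum_j|\xi_j|_\GG\Bigr)^2dA_\GG,
\]
where $\GG$ ranges over all inner products. This is the planar case of
Petty's minimal surface area \cite{Pet}, and the first inequality
below goes back to Behrend \cite{Beh}.

\begin{lemma}\label{petty}
Fix a metric. Let $a_j=|\xi_j|$, and let $s_{ij}\ge0$ be the sine of
the angle between $\xi_i$ and $\xi_j$. For $\tau^2\ge\frac12$, summing
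over all ordered pairs,
\begin{align}
\PP&\le2\sum s_{ij}\,a_ia_j\,dA,\label{P1}\\
\PP&\le\sum\bigl(\tfrac12+s_{ij}^2\bigr)a_ia_j\,dA
\le\sum\frac{\tau^2+s_{ij}^2}{\tau^2+\frac12}\,a_ia_j\,dA.\label{P2}
\end{align}
Moreover $\PP(\xi_1,\xi_2)=4|\xi_1\wedge\xi_2|$, and $\PP$ is a
continuous function of the $\xi_j$.
\end{lemma}

\begin{proof}
Let $\theta_j$ be the direction of $\xi_j$. Put $M=\sum a_j$ and
$V=\sum s_{ij}^2a_ia_j$, so that
$2V=M^2-|\sum a_je^{2i\theta_j}|^2$. If the $\xi_j$ are parallel, then
$\PP=0$. Otherwise the infimum is attained. In a minimizing metric
$\sum a_je^{2i\theta_j}=0$, so $M^2=2V\le2\sum s_{ij}a_ia_j$, with
equality for two covectors. This proves \eqref{P1}, whose right side
does not depend on the metric.

For $dA_\GG=dA$ we have
$(\sum|\xi_j|_\GG)^2\le M\sum|\xi_j|_\GG^2/a_j$, and the infimum of
the last sum is $\sqrt{2V}$. Thus $\PP/dA\le M\sqrt{2V}\le M^2/2+V$.
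The second inequality in \eqref{P2} follows from $V\le M^2/2$.
Continuity holds at parallel tuples by \eqref{P1}, and elsewhere
because the minimizers stay in a compact set.
\end{proof}

\section{Lenses and their bands}\label{lenses}

For $B\ge0$, let $L_B$ be the plane with polar coordinates $r\ge0$ and
$\psi\in\R/2\pi(1+B)\Z$, and with the metric
\[
\Bigl(1+\frac B{\sqrt{1-r^2}}\Bigr)^2dr^2+r^2d\psi^2\quad(r<1),
\qquad dr^2+r^2d\psi^2\quad(r\ge1).
\]
The disk $r\le1$ is the \emph{lens}, and its exterior is part of a
flat cone. The metric is smooth at the origin. It is continuous across
$r=1$ when arclength is used as the radial coordinate.

Consider a unit vector making an angle $\theta$ with $\partial_r$. Put
$c=r\sin\theta$ and $p=\sqrt{\max(1-r^2,0)}$; we only consider vectors
with $|c|<1$. Let $\tilde\theta$ be the argument of
$\cos\theta+ip\sin\theta$ nearest to $\theta$, and put
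\[
\Psi=\psi+\theta+B\tilde\theta,\qquad K=\sqrt{1-c^2}.
\]

Both $c$ and $\Psi$ are constant along geodesics. For $c$ this is
Clairaut's relation, and for $\Psi$ it is clear outside the lens.
Inside, parametrize the geodesic by $t\in[-\frac\pi2,\frac\pi2]$ so
that $p=K\cos t$ and $r\cos\theta=K\sin t$. Then the length element is
$(p+B)\,dt$, and
\[
d\psi=(p+B)\frac c{r^2}\,dt,\qquad d\theta=-p\frac c{r^2}\,dt,\qquad
d\tilde\theta=-\frac c{r^2}\,dt.
\]
Hence $d\Psi=0$. We also see that the geodesic has length $2K+\pi B$
in the lens, which is $\pi B$ more than the corresponding Euclidean
chord.

At a given point, $\Psi$ increases with $\theta$. The geodesics with a
given $\Psi$ and $|c|<1$ therefore foliate a region, which we call a
\emph{band}. It consists of the open lens and two half-strips of
width~$2$, whose \emph{axes} are the rays $\psi=\Psi$ and
$\psi=\Psi+\pi(1+B)$. Let $\varphi_\Psi$ be equal to $c$ on the band,
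extended continuously by $\pm1$. It is odd under the half-turn of
$L_B$. Differentiating $c=r\sin\theta$ in $\psi$ at fixed $\Psi$ gives
\begin{equation}\label{w}
w:=|d\varphi_\Psi|=\frac1{\partial_\theta\Psi}=\frac K{K+B\cos t}
\end{equation}
in the lens, while $w=1$ in the half-strips.

For $c=\cos b$ and $c'=\cos b'$ with $0<b,b'<\pi$, put
\[
\omega_-=|b-b'|,\qquad\omega_+=\min(b+b',\,2\pi-b-b').
\]
Define $\tilde\omega=\tilde\omega(\omega)\in[0,\pi]$ by
\begin{equation}\label{omt}
\cos\tilde\omega=\frac{\cos\omega-cc'}{KK'}\qquad
(\omega_-\le\omega\le\omega_+),
\end{equation}
where $K'=\sqrt{1-c'^2}$. Put $\tilde\omega=0$ for
$\omega\le\omega_-$ and $\tilde\omega=\pi$ for $\omega\ge\omega_+$.

\begin{lemma}\label{cross}
If $0<\Psi'-\Psi<\pi(1+B)$, the geodesics $(\Psi,c)$ and $(\Psi',c')$
cross exactly once, at the angle $\omega\in(0,\pi)$ determined by
\[
\omega+B\tilde\omega(\omega)=\Psi'-\Psi.
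\]
In particular, $\int|d\varphi_\Psi\wedge d\varphi_{\Psi'}|=4$.
\end{lemma}

\begin{proof}
Given $\omega$, the equations $c=r\sin\theta$ and
$c'=r\sin(\theta+\omega)$ determine $r$ and $\theta$, and they imply
\[
(KK')^2-(\cos\omega-cc')^2=(1-r^2)\sin^2\omega.
\]
For $r<1$, the unit vectors $(\cos\theta+ip\sin\theta)/K$ for the two
directions have inner product \eqref{omt}. For $r\ge1$ they are equal
or opposite, according to the sign of $\cos\omega-cc'$. So the two
values of $\tilde\theta$ differ by $\tilde\omega(\omega)$. Finally,
$\omega+B\tilde\omega$ increases strictly from $0$ to $\pi(1+B)$, and
$\psi$ is determined by $\Psi$.
\end{proof}

In a half-strip, let $x$ be the Euclidean coordinate along the axis.
The \emph{body} $H$ of a band consists of the lens and the points of
its half-strips with $x\le(2-|c|)/\sqrt3$. Put
\[
T=\frac1{\sqrt3},\qquad F(y)=\frac{1-y}{1+y}.
\]
Thus $T$ is the area of an equilateral triangle of height $1$.

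\begin{lemma}\label{flat}
Consider bands whose axes are at least $\pi/3$ apart. They are
disjoint in $r>2$. A point of a band outside its body lies in at most
one other band, namely the next one on that side. If the two axes make
an angle $\pi(1+\eps)/3$, such points exist only for $\eps<1$, and
they form a triangle of area
\[
TF(y),\qquad y=\frac{\sin(\pi\eps/3)}{\sin(\pi/3)}.
\]
\end{lemma}

\begin{proof}
The first assertion is clear. Let the axis be $\psi=0$. On the side
$\psi>0$, the points outside the body satisfy $\psi<\pi/3$ and
$r\cos(\psi-\pi/6)>1$. This excludes them from the half-strips with
axis at an angle $\le-\pi/3$ or $\ge2\pi/3$. If the next axis is at
the angle $\gamma=\pi(1+\eps)/3<2\pi/3$, the overlap is a triangle
with base $\cot\frac\gamma2-\cot\frac\pi3$ on the edge of the strip
and base angles $\pi/3$ and $\gamma$. Its area is
$T\tan\frac{\pi(1-\eps)}6\tan\frac{\pi(2-\eps)}6=TF(y)$.
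\end{proof}

The next lemma explains the choice of metric. It is an instance of
Clark's quadrature formula for a finite Blaschke product \cite{Cla}.

\begin{lemma}\label{quad}
Let $D\ge3$ be an integer and $B=(D-3)/3$. Consider the $D$ bands with
$\Psi_j=\Psi_0+j\pi/3$. At almost every point of the body of any one
of them,
\begin{equation}\label{quadeq}
\sum_jw_j=3,\qquad\sum_jw_je^{2i\theta_j}=0,
\end{equation}
where the sums run over the bands containing the point.
\end{lemma}

\begin{proof}
Outside the lens, the union of the bodies is the regular $2D$-gon
circumscribed about the lens. There each point lies in three strips
making angles of $\pi/3$.

Inside the lens, put $z=e^{2i\theta}$ and $\zeta=(1-p)/(1+p)$. Then
$e^{2i\tilde\theta}=(z+\zeta)/(1+\zeta z)$, so
\[
\mathcal B(z):=e^{6i(\Psi-\Psi_0)}
=e^{6i(\psi-\Psi_0)}z^3\Bigl(\frac{z+\zeta}{1+\zeta z}\Bigr)^{D-3}.
\]
The roots of $\mathcal B=1$ are the points $z_j=e^{2i\theta_j}$, and
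$z_j\mathcal B'(z_j)=3/w_j$ by \eqref{w}. Apply the residue theorem to
$dz/(z(\mathcal B-1))$ and $dz/(\mathcal B-1)$, which are regular at
infinity.
\end{proof}

\section{Reduction to a single cell}\label{reduction}

\begin{definition}
A \emph{cell} with $d\ge2$ sides is a cyclic sequence of $d$ pairs
$(\sigma_j,m_j)$, with $0\le\sigma_j\le1$ and $m_j\ge0$, such that
$D=\sum\sigma_j\ge1$ and $\sigma_j=1$ whenever $m_j>0$. A side is
\emph{full} if $\sigma_j=1$, and \emph{active} if its weight $m_j$ is
positive.
\end{definition}

We realize a cell in $L_B$ with $B=\max(D-3,0)/3$. Divide the
$\psi$-circle into $2d$ arcs with lengths proportional to
$\sigma_1,\dots,\sigma_d,\sigma_1,\dots,\sigma_d$. For a full side,
let $\Psi_j$ be the midpoint of one of its two arcs, and put
$\varphi_j=\varphi_{\Psi_j}$. The arcs of a full side have length
$\pi/3$ if $D\ge3$. If $D<3$, there are at most two full sides and
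$L_B$ is the Euclidean plane.

The $2d$ junctions of consecutive arcs are the \emph{corners}. At a
corner between two full sides $i,j$, the \emph{corner triangle} is the
part of the sector between their axes where
\[
|\varphi_i|<1,\qquad|\varphi_j|<1,\qquad|\varphi_i|+|\varphi_j|\ge1.
\]
The map $(|\varphi_i|,|\varphi_j|)$ sends it bijectively onto a
triangle of area $\frac12$. For $D\ge3$ it is the equilateral triangle
of Lemma~\ref{flat} with $\eps=0$. It meets the band of no other full
side. A corner is \emph{solid} if both its sides are active. Put
\[
q(m,m')=T\Bigl(\frac{m^2+m'^2}4+\frac52mm'\Bigr),\qquad
\mu=\sqrt3-\frac32.
\]

\begin{definition}
The \emph{cost} $\EE$ of a cell is the sum of the following terms:
\begin{enumerate}
\item the integral of $\PP\bigl((m_j\,d\varphi_j)_j\bigr)$ over the
complement in $L_B$ of the triangles at the solid corners;
\item $q(m_i,m_j)$ for each solid corner, with sides $i,j$;
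\item $\mu T(m_i^2+m_j^2)$ for each other corner, with sides $i,j$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{cell}
A cell with $d$ sides and $\sum m_j\le1$ has cost at most $\Phi(d)$.
\end{proposition}

We prove this in Section~\ref{cost}. Here we deduce the main
inequality.

\begin{proof}[Proof of \eqref{mainineq}]
Fix a small $\delta>0$. For each $Y\in\TT$ we construct weighted
families of curves on $\Sigma$, and a conformal structure adapted to
them.

\smallskip\noindent\emph{Step 1: the bands.}
Give each edge $e$ of the critical graph of $Y$ the parameters
\[
\sigma_e=\min(l_e/\delta,1),\qquad m_e=\max(l_e-2\delta,0).
\]
Each face becomes a cell of total weight at most $1$, and
\begin{equation}\label{weight}
2\sum_em_e\ge n(1-2\bar d\delta).
\end{equation}
Map the corresponding disk of $\Sigma$ onto $\{r\le3\}\subset L_B$,
sending each boundary arc linearly in angle to the arc of the same
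side. Radially, put $r=\sin(3\pi|u|/2)$ for $|u|\le\frac13$ and
$r=3|u|$ otherwise.

In the collar $2\le r\le3$ we modify $\varphi_j$. We interpolate
linearly in $r$ between its values at $r=2$ and the function which is
linear on the two arcs of side $j$ and equals $\pm1$ elsewhere. At
each point of the collar at most one of the $d\varphi_j$ is nonzero.
The functions attached to the two sides of an edge now agree along it,
up to sign.

\smallskip\noindent\emph{Step 2: cutting the corners.}
Consider a trivalent vertex of the lifted graph whose three edges have
lengths $l_1,l_2,l_3>\delta$, and put
$t=\min(1,\,\min_il_i/\delta-1)$. In the sector between the axes of
the first two edges, put
\[
x_1=1-|\varphi_1|,\qquad x_2=1-|\varphi_2|,\qquad x_3=0,
\]
and define the $x_i$ similarly at the other two corners. These
functions are continuous across the edges. The condition
$x_1+x_2+x_3\le1$ defines a disk $\mathcal N$ around the vertex. It
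contains the three corner triangles and meets no other band, and
different such disks have disjoint interiors. In $\mathcal N$, replace
the functions $|\varphi_i|$ by $1-x_i'$, where
\[
x_i'=x_i+\frac t3(1-x_1-x_2-x_3).
\]
This changes nothing on $\partial\mathcal N$. The function $x_i'$
keeps the weight of the $i$th edge.

We now have, on each piece of $\Sigma$, a list of weighted functions,
which we denote by $(m,\varphi)$. In the disk coordinates they are
Lipschitz, with a constant independent of $Y$. The covectors
$m\,d\varphi$ depend continuously on $Y$, in the sense of convergence
almost everywhere. This remains true when an edge shrinks to a point:
first its weight vanishes, then the parameters $t$ at its ends vanish,
and then its arcs in $L_B$ shrink to points.

\smallskip\noindent\emph{Step 3: the curves.}
Let $m_e>0$. For all but finitely many $c\in(0,1)$, the level arcs
$|\varphi|=c$ belonging to $e$ join up into two closed curves on
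$\Sigma$. Each runs through the disks on the two sides of $e$ and
crosses each lift of $e$ once.

These curves are noncontractible. In the universal cover of $\Sigma$,
such a curve corresponds to the product of the half-turns about the
two ends of an edge of the dual triangulation, where the half-turns
are lifts of $J$. The product is trivial only if the two ends
coincide. The edge would then bound a disk, which would contain a
vertex in its interior. The half-turn about that vertex moves the only
vertex of the boundary. It therefore maps the boundary to a disjoint
curve, and the disk to a strictly smaller or strictly larger one. This
is impossible for an involution.

\smallskip\noindent\emph{Step 4: the total cost.}
Make the graph trivalent by inserting edges of length zero. These
count as sides with $\sigma=m=0$. Let $d_v$ and $\EE_v$ be the number
of sides and the cost of the face $v$. We claim that
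\begin{equation}\label{total}
\int_\Sigma\PP(m\,d\varphi)\le\sum_v\EE_v\le\sum_v\Phi(d_v)
\le n\Phi(\bar d).
\end{equation}
The last two inequalities follow from Proposition~\ref{cell} and the
concavity of $\Phi$. For the first, it suffices to compare the
contribution near each vertex with the terms (2) and (3) of its three
corners.

If all three edges are active, then $t=1$, and $(x_1',x_2',x_3')$ maps
the three corner triangles bijectively onto the standard simplex. View
the simplex as an equilateral triangle of height $1$. By \eqref{P2},
the contribution is at most
\[
T\Bigl(\frac12\sum_im_i^2+\frac52\sum_{i<j}m_im_j\Bigr)
=\sum_{i<j}q(m_i,m_j).
\]

Suppose that only the first two edges are active. For any value of
$t$, the map $(x_1',x_2')$ covers a triangle of area $\frac12$ exactly
once, and the same holds for $(x_1,x_2)$ at a vertex which was not
cut. The contribution is
\[
2m_1m_2=2\sqrt3\,Tm_1m_2\le q(m_1,m_2)+\mu T(m_1^2+m_2^2).
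\]
The last term is supplied by the two corners which are not solid. With
at most one active edge, the contribution is zero. This proves
\eqref{total}.

\smallskip\noindent\emph{Step 5: the conformal structure.}
Fix $\eta>0$. At almost every point of each disk, choose the metric
$\GG$, of determinant $1$ in the coordinate $u$, which minimizes
\[
\sum m\,|d\varphi|_\GG+\eta\sqrt{\tr\GG}.
\]
This function is proper and strictly convex on the hyperbolic plane of
such metrics. So $\GG$ is unique and $J$-invariant, and it depends
continuously on the covectors. Its distortion is bounded independently
of $Y$. As $\eta$ decreases to $0$, the square of the minimum
decreases to $\PP$. By Dini's theorem, the convergence is uniform on
bounded sets of covectors. Hence
\[
\int_\Sigma\Bigl(\sum m\,|d\varphi|_\GG\Bigr)^2dA_\GG
\le n\Phi(\bar d)+o(1)\qquad(\eta\to0),
\]
uniformly in $Y$.

By Lemma~\ref{onto}, we can choose $Y$ so that $\GG$ is conformally
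equivalent to the given metric on $\Sigma$. Transport the functions
$\varphi$ by the resulting quasiconformal homeomorphism. They remain
continuous and of class $W^{1,2}$, so the coarea formula applies
\cite{MSZ}. The last integral is conformally invariant. By Step~3 and
the Cauchy--Schwarz inequality, in the given metric,
\[
2\sys\sum_em_e\le\int_\Sigma\sum m\,|d\varphi|\,dA
\le\Bigl(\area\cdot\bigl(n\Phi(\bar d)+o(1)\bigr)\Bigr)^{1/2}.
\]
Use \eqref{weight}, and let $\eta\to0$ and then $\delta\to0$.
\end{proof}

\section{Bounding the cost of a cell}\label{cost}

In this section we prove Proposition~\ref{cell}. By homogeneity we may
assume that $\sum m_j=1$. Put $Q=\sum m_j^2$. We start with a bound
which is useful when the weights are concentrated.

\begin{lemma}\label{crude}
We have $\EE\le8-(8-T)Q$.
\end{lemma}

\begin{proof}
By \eqref{P1} and Lemma~\ref{cross}, the integral over all of $L_B$ is
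at most $8(1-Q)$. A solid corner triangle accounts for $2m_im_j$ in
this bound, and $q(m_i,m_j)\le2m_im_j+\frac T4(m_i^2+m_j^2)$. Also
$\mu<\frac14$, and each side belongs to four corners.
\end{proof}

If at most two sides are active, then $Q\ge\frac12$, so
$\EE<4.3<\Phi(2)$. From now on we assume that at least three sides are
active. Then $D\ge3$ and $B=(D-3)/3$. Fix $\tau=0.81$ and put
\[
k(s)=\frac{\tau^2+s^2}{\tau^2+\frac12},\qquad
h(\omega)=\frac{(\sin\omega-\tau)^2}{(\tau^2+\frac12)\sin\omega}.
\]
We will use the constants
\begin{gather*}
C=\frac{8\tau}{\tau^2+\frac12}\approx5.60505,\qquad
\lambda=2\pi-C\approx0.67813,\\
\beta=4h(\pi/2)\approx0.12490,\qquad\kappa\approx4.99315.
\end{gather*}
Note that $k(\sin\omega)=\bigl(C/4+h(\omega)\bigr)\sin\omega$ and
$k(0)/2+k(\sqrt3/2)=3/2$. For two distinct active sides, let
$\omega_{ij}(c,c')$ be the crossing angle of Lemma~\ref{cross}. Using
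$(\varphi_i,\varphi_j)$ as coordinates, we get
\begin{equation}\label{Iij}
\int k(s_{ij})w_iw_j\,dA=C+I_{ij},\qquad
I_{ij}=\iint_{(-1,1)^2}h(\omega_{ij})\,dc\,dc'\ge0.
\end{equation}
Put also
\[
A(D)=k(0)\Bigl(\int_Hw^2\,dA+2T\Bigr).
\]

A \emph{gap} is a maximal run of inactive sides. Its \emph{size} is
the smaller of $1$ and the sum of its $\sigma_j$. For $0\le\eps\le1$,
put
\[
Z(\eps)=(0.596+0.251\eps)F(\eps)-0.059.
\]
This function is convex and decreasing, with $Z(0)=0.537$ and
$Z(1)<0$. Let $Z_i$ be the sum of $Z$ over the sizes of the gaps
adjacent to the active side $i$. There are at most two such gaps.

\begin{lemma}\label{schur}
We have
\[
\EE\le C(1-Q)+\sum_iR_im_i^2,\qquad
R_i=A(D)+\sum_{j\ne i}I_{ij}+Z_i,
\]
where the sums run over the active sides.
\end{lemma}

\begin{proof}
At a point which lies in the body of every active band containing it,
we bound $\PP$ by the last expression in \eqref{P2}. At a point lying
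in only one band, $\PP=0$. By Lemma~\ref{flat}, any other point lies
in exactly two flat strips, whose angle has sine $s\ge\sqrt3/2$. There
\[
\PP/dA=4s\,m_im_j\le2k(s)m_im_j+\bigl(2s-k(s)\bigr)(m_i^2+m_j^2),
\]
and $0\le2s-k(s)\le k(0)$. At a solid corner we use instead
\[
q(m_i,m_j)\le T\Bigl(\frac{k(0)}2(m_i^2+m_j^2)
+2k(\sqrt3/2)\,m_im_j\Bigr).
\]

By \eqref{Iij}, the mixed terms add up to
$\sum_{i\ne j}(C+I_{ij})m_im_j$. Since $I_{ij}=I_{ji}\ge0$, this is at
most $C(1-Q)+\sum_im_i^2\sum_{j\ne i}I_{ij}$.

If the four corners of side $i$ are solid, the coefficient of $m_i^2$
in the remaining terms is at most $A(D)$. An adjacent gap of size
$\eps$ affects two of these corners, and adds
\[
2T\Bigl(\mu-\frac{k(0)}2+\bigl(2s-k(s)\bigr)F(y)\Bigr),
\]
with $y$ as in Lemma~\ref{flat} and
$s=\sin\frac{\pi(1+\eps)}3\le\frac{\sqrt3}2(1+\frac y2)$. By concavity
in $s$, we have $2s-k(s)\le0.5159+0.2173y$. Also
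$2T(\mu-k(0)/2)<-0.059$. So the added term is at most $Z(y)$, and
$Z(y)\le Z(\eps)$ because $y\ge\eps$.
\end{proof}

\begin{lemma}\label{regular}
For a cell with $M\ge3$ sides, all active, each $R_i$ equals
\[
\Lambda_M=C+\lambda M-\kappa.
\]
\end{lemma}

\begin{proof}
By \eqref{quadeq}, we have $\sum_jk(s_{ij})w_j=3$ on the body $H$ of
band $i$. Outside $H$, this band meets the others only in four corner
triangles. Hence
\[
R_i+(M-1)C=3\int_Hw\,dA+4T\Bigl(\frac{k(0)}2+k(\sqrt3/2)\Bigr).
\]
By the coarea formula, $\int_Hw\,dA=2\sqrt3+2\pi B$. So the right side
is $8\sqrt3+2\pi(M-3)=2\pi M-\kappa$.
\end{proof}

When some sides are inactive, $D$ need not be an integer and
\eqref{quadeq} is not available. We then compare the cell with the two
nearest integer cases.

\begin{lemma}\label{compare}
Let $D=N+\eps$, where $N\ge3$ is an integer and $0\le\eps\le1$. Put
$\alpha=0$ if $N=3$, and otherwise
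\[
\alpha=\frac{(D-3)^{-2}-(N-2)^{-2}}{(N-3)^{-2}-(N-2)^{-2}}.
\]
Then for every active side $i$,
\[
A(D)+\sum_{j\ne i}I_{ij}\le\Lambda_{N+1}+\beta-0.541\,\alpha.
\]
\end{lemma}

\begin{proof}
Fix $(c,c')$ and put
\[
f_D(\omega)=\frac{3\omega+(D-3)\tilde\omega(\omega)}\pi.
\]
This is an increasing homeomorphism from $[0,\pi]$ onto $[0,D]$. By
Lemma~\ref{cross}, the numbers $f_D(\omega_{ij})$ lie in $[1,D-1]$ and
are at least $1$ apart. For the cell of Lemma~\ref{regular}, they are
$1,\dots,M-1$.

Let $\omega_\tau=\arcsin\tau<0.95<\pi/3$. Write $h=h_-+h_0+h_+$, with
the three terms supported in $(0,\omega_\tau]$,
$[\omega_\tau,\pi-\omega_\tau]$ and $[\pi-\omega_\tau,\pi)$. For each
of them, put $U_*(M)=\sum_{j=1}^{M-1}h_*(f_M^{-1}(j))$.

\smallskip\noindent\emph{The middle term.}
The superlevel sets of $h_0$ are open intervals, and its maximum is
$\beta/4$. Let $I$ be such an interval. Since $f_{N+1}(I)$ is at least
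as long as $f_D(I)$, the number of $\omega_{ij}$ in $I$ exceeds the
number of integers in $f_{N+1}(I)$ by at most one. Since
$0\le f_{N+1}-f_N\le1$, the latter number exceeds the number of
integers in $f_N(I)$ by at most one. Integrating over the levels gives
\begin{equation}\label{mid}
\sum_jh_0(\omega_{ij})\le\alpha U_0(N)+(1-\alpha)U_0(N+1)
+(1+\alpha)\frac\beta4.
\end{equation}

\noindent\emph{The end terms.}
The function $h_-$ is convex and nonincreasing. We claim that
\begin{equation}\label{end}
\sum_jh_-(\omega_{ij})\le\alpha U_-(N)+(1-\alpha)U_-(N+1)
+\alpha h_-(\omega_+).
\end{equation}
The $l$th smallest of the $\omega_{ij}$ is at least
$\omega_l(D):=f_D^{-1}(l)$, which is nonincreasing in $D$. This proves
\eqref{end} when $N=3$.

Let $N\ge4$, and let $D$ vary in $[N,N+1]$. If $l\ge N-1$, then
$\omega_l\ge\pi/3$ and the term vanishes. All terms vanish if
$\omega_-\ge\omega_\tau$. So suppose that $l\le N-2$ and
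$\omega_-<\omega_\tau$, and put $\omega^*=\min(\omega_+,\omega_\tau)$.
As long as $\omega_l<\omega^*$, it is the solution of
\[
(D-3)^{-2}=\frac{\tilde\omega(\omega)^2}{(\pi l-3\omega)^2}.
\]
By \eqref{omt}, the derivative of $\tilde\omega^2$ is
$2(\tilde\omega/\sin\tilde\omega)\sin\omega/(KK')$, which increases on
$(\omega_-,\omega^*)$. So the right side is a product of two
nonnegative increasing convex functions, and is itself increasing and
convex. It follows that $\min(\omega_l,\omega^*)$ is a concave
function of $(D-3)^{-2}$. Therefore
$h_-(\min(\omega_l,\omega^*))$ is a convex function of $(D-3)^{-2}$.

This function is at least $h_-(\omega_l)$, with equality unless
$\omega_l>\omega_+$, when it is at most $h_-(\omega_+)$. Since
$f_D(\omega_+)\ge D-3$, the exceptional case cannot occur at $D=N+1$,
and it can occur at $D=N$ only for $l=N-2$. Summing over $l$ proves
\eqref{end}. The symmetry $(\omega,c')\mapsto(\pi-\omega,-c')$ gives
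the corresponding bound for $h_+$.

The image of $dc\,dc'$ under $\omega_+$ is $(\sin x-x\cos x)\,dx$. On
$[0,\omega_\tau]$ we have $1-x\cot x\le0.36x^2$ and
$\tau-\sin x\le\tau(1-x/\omega_\tau)$. So the two error terms have
total integral
\[
2\alpha\iint h_-(\omega_+)\,dc\,dc'
\le\frac{2\alpha}{\tau^2+\frac12}\cdot
\frac{0.36\,\tau^2\omega_\tau^3}{30}\le0.012\,\alpha.
\]

\noindent\emph{The term $A(D)$.}
The flat part of the body does not depend on $D$. By \eqref{w}, the
integral of $w^2$ over the lens is
\[
\int_{-1}^1\int_{-\pi/2}^{\pi/2}K\Bigl(\frac1{\cos t}
-\frac{K\sin^2t}{\cos t\,(K+B\cos t)}\Bigr)\,dt\,dc.
\]
The integrand increases with $B$ and is convex in $B^{-2}$. Hence
$A(D)\le\alpha A(N)+(1-\alpha)A(N+1)$.

Now integrate \eqref{mid} and the two end estimates over $(c,c')$, and
add the last inequality. By Lemma~\ref{regular}, the total is at most
\[
\alpha\Lambda_N+(1-\alpha)\Lambda_{N+1}+(1+\alpha)\beta+0.012\,\alpha.
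\]
Finally, $\Lambda_{N+1}-\Lambda_N=\lambda$ and
$\lambda-\beta-0.012>0.541$.
\end{proof}

\begin{lemma}\label{rows}
Suppose that some side is inactive, so that $d\ge4$. Then
$R_i-\Lambda_d$ is at most
\begin{enumerate}
\item $0.137$ if $d\ge6$;
\item $0.2$ if $d=5$ and $D\ge4$, and $0.521$ if $d=5$ and $D<4$;
\item $\beta+0.537$ if $d=4$, and $\beta$ if in addition $i$ is not
adjacent to the inactive side.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{compare} with $N=\min(\lfloor D\rfloor,d-1)$. From
the formula for $\alpha$ we get $\alpha\ge F(\eps)$ for $N\ge5$, and
$\alpha\ge(1-\frac23\eps)F(\eps)$ for $N=4$. We also have
\[
(0.055+0.251\eps)F(\eps)\le0.071,\qquad\eps F(\eps)\le3-2\sqrt2.
\]
Each of these amounts to a quadratic inequality in $\eps$. With
$Z^+=\max(Z,0)$, it follows that
\begin{equation}\label{Zalpha}
Z^+(\eps)-0.541\,\alpha\le
\begin{cases}0.012&(N\ge5),\\0.074&(N=4),\\0.537&(N=3).\end{cases}
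\end{equation}

The sizes $\eps'$ of the gaps satisfy
\[
\sum(1-\eps')\le d-D=(d-N-1)+(1-\eps).
\]
Since $Z$ is convex and decreasing and $Z(1)<0$, we deduce that
\[
Z_i\le
\begin{cases}
Z^+(\eps)&(N=d-1),\\
0.537+Z^+(\eps)&(N=d-2),\\
1.074&(N\le d-3).
\end{cases}
\]
Moreover $\Lambda_{N+1}=\Lambda_d-(d-N-1)\lambda$. If $N=d-1$, the
stated bounds follow from \eqref{Zalpha}. If $N=d-2\ge4$ or
$N\le d-3$, we get $R_i\le\Lambda_d+\beta$. In the remaining case,
$N=3$ and $d=5$, we get
$R_i-\Lambda_d\le\beta+1.074-\lambda<0.521$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cell}]
If $R_i\le\Lambda_d+x$ for all $i$, then Lemma~\ref{schur} gives
\begin{equation}\label{final}
\EE\le C+(\lambda d-\kappa+x)Q.
\end{equation}
Note that $1/Q$ is at most the number of active sides.

Suppose first that $d\le7$ and all sides are active. Then $x=0$ and
$\lambda d-\kappa<0$, so $\EE\le2\pi-\kappa/d\le\Phi(d)$.

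Next suppose that $d\le7$ and some side is inactive. We use
Lemma~\ref{rows}.
\begin{itemize}
\item If $d=7$, then $\EE\le C<5.617<\Phi(7)$.
\item If $d=6$, then $Q\ge\frac15$ and $\EE<5.448<\Phi(6)$.
\item If $d=5$, then either $x=0.2$ and $Q\ge\frac14$, or $x=0.521$
and $Q\ge\frac13$. In both cases $\EE<5.26<\Phi(5)$.
\item If $d=4$, the three numbers $C-R_i$ are at least $2.155$,
$1.618$ and $1.618$. By Lemma~\ref{schur} and the Cauchy--Schwarz
inequality,
\[
\EE\le C-\Bigl(\frac1{2.155}+\frac2{1.618}\Bigr)^{-1}<5.02<\Phi(4).
\]
\end{itemize}

Finally let $d\ge8$, and put $Q_d=(8-\Phi(d))/(8-T)$. If $Q\ge Q_d$,
we conclude by Lemma~\ref{crude}. Otherwise \eqref{final} gives
\[
\EE-\Phi(d)\le C+(\lambda d-\kappa+0.137)Q_d-\Phi(d).
\]
The right side is a concave quadratic function of $d$. To four decimal
places, its values at $d=8,9,10$ are $-0.0090$, $-0.0009$ and
$-0.0232$. It is therefore negative for all integers $d\ge8$.
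\end{proof}

\section{Extremal surfaces}\label{extremal}

Let $S$ be one of the following triangulated surfaces, in which every
vertex has valence $d$:
\begin{enumerate}
\item the octahedron ($d=4$) or the icosahedron ($d=5$);
\item the plane triangulated by the lines $x\in\Z$, $y\in\Z$ and
$x+y\in\Z$ ($d=6$);
\item the quotient of this plane by the lattice
$\{(x,y)\in\Z^2:x+6y\equiv0\bmod n\}$, where $n\ge32$ is even.
\end{enumerate}
The torus in (3) has $n$ vertices. Every nonzero vector of the lattice
satisfies $\max(|x|,|y|,|x+y|)\ge6$. Indeed, otherwise $|x+6y|\le30$,
so $x=-6y$ and the vector is zero. Hence every noncontractible closed
walk in the dual graph has length at least $12$.

Let $\Sigma$ be a double cover of $S$ branched at all the vertices.
Make each triangle flat and equilateral of height $2$. The vertices
become cone points of angle $2\pi d/3$. Replace the unit disk around
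each of them by the lens with $B=(d-3)/3$.

The preimage of an edge of $S$ is a closed curve, which we call a
\emph{core}. The bands along it in its two lenses join into an annulus
foliated by closed geodesics of length
\[
\ell=\frac8{\sqrt3}+2\pi B=\frac{2\pi d-\kappa}3.
\]
Outside the lenses, almost every point lies in three such annuli,
which cross at angles of $\pi/3$. So \eqref{quadeq} holds almost
everywhere on $\Sigma$.

\begin{proposition}\label{sys}
Every noncontractible loop in $\Sigma$ has length at least~$\ell$.
\end{proposition}

\begin{proof}
By \eqref{quadeq} and the Cauchy--Schwarz inequality, the transverse
coordinates $\varphi_e\in(-1,1)$ of the annuli satisfy
\[
\sum_e|d\varphi_e(v)|\le\frac3{\sqrt2}\,|v|
\]
for every tangent vector $v$. Let $N$ be the sum of the geometric
intersection numbers of the loop with the cores. The loop meets each
level curve of $\varphi_e$ at least as often as its intersection
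number with the core. Hence its length is at least $2\sqrt2N/3$. If
$N\ge2d$, this exceeds $\ell$, because $(2\pi-4\sqrt2)d<\kappa$ for
$d\le6$.

Suppose that $N<2d$. Give $\Sigma$ the hyperbolic metric in which the
triangles are regular with angles $\pi/d$. The cores are then closed
geodesics. Push the geodesic representative of the loop slightly to
one side, so that it avoids the vertices. It defines a closed walk of
length $N$ without backtracking in the dual graph, and this projects
to such a walk in the dual graph of $S$. The latter graph has
girth~$d$, so the projection is a simple cycle. In case (3) it is
contractible.

On the cube, the dodecahedron and the hexagonal tiling, a cycle of
length less than $2d$ bounds one face, two adjacent faces, or three
faces around a vertex. Our cycle lifts to a closed walk in $\Sigma$,
so it encloses an even number of branch points. Thus it bounds two
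adjacent faces, and the loop is homotopic to a core.

It remains to treat this case. In the universal cover, the annulus
around the core lifts to a closed strip. Its geodesics are orthogonal
to a common transversal, so arclength along them defines a function
$f$ with $|df|=1$. The deck transformation of the core increases $f$
by $\ell$. On the boundary of the strip, $f$ is also arclength.

In each component of the complement, replace the lenses by the
original flat cones. This does not increase lengths. The component
becomes flat with cone angles greater than $2\pi$. Its boundary
consists of segments and of circular arcs bending away from it. It is
therefore a CAT(0) space in which the boundary is a geodesic. The
nearest-point projection onto the boundary extends $f$ to an
equivariant $1$-Lipschitz function on the universal cover. Hence the
loop has length at least $\ell$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
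A lens has area $2\pi B(1+B)$ more than the cone it replaces. So the
area of $\Sigma$ per vertex is
\[
\frac{8d}{3\sqrt3}+2\pi B(1+B)=\frac{d\,\ell}3.
\]
In cases (1) and (3), Proposition~\ref{sys} gives
\[
\SR(\Sigma)=\frac{3\ell}{nd}=\frac1n\Bigl(2\pi-\frac\kappa d\Bigr)
=\frac{\Phi(d)}n.
\]
Since $d=6-6\chi/n$, equality holds in \eqref{mainineq}. The deck
involution $J$ is an isometry. The metric can be approximated
uniformly by smooth $J$-invariant metrics, and $\SR$ is continuous
under such approximation.
\end{proof}

Corollary~\ref{biell} is the case $\chi=0$, $n=2g-2$.

\section{Other hyperelliptic surfaces}\label{other}

In this section we prove Theorems~\ref{hyp} and~\ref{klein}. The
inequality of Theorem~\ref{hyp} is \eqref{mainineq} with $\chi=2$ and
$n=2g+2$. The octahedron and the icosahedron give equality for $g=2$
and $g=5$.

The orientable double cover of a Klein surface $X=n\RP^2$ has genus
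$n-1$. It has twice the area of $X$, and its systole is at least that
of $X$. This gives the inequality of Theorem~\ref{klein}. Both
asymptotic statements now follow from one family of examples.

\begin{proposition}
There are hyperelliptic Klein surfaces $X=n\RP^2$ with
\[
\sys(X)\ge\ell,\qquad\area(X)\le\frac{n\ell^2}{\Phi(6)}+O(\sqrt n),
\]
where $\ell=4\pi-\kappa/3$.
\end{proposition}

\begin{proof}
Consider the plane $S$ of case (2) in Section~\ref{extremal}, with the
quotient metric. It is tiled by hexagons, each containing one branch
point and the quotient of one lens. Let $\Omega$ be a disk made of $n$
hexagons, of which $O(\sqrt n)$ meet $\partial\Omega$. The double of
$\Omega$ is a sphere with $2n$ marked points. Let $\tilde X$ be its
double cover branched at these points.

The reflection of the sphere has two lifts to $\tilde X$. One of them
fixes the preimage of $\partial\Omega$ pointwise. The other is a free
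orientation-reversing involution, and we let $X$ be the quotient by
it. Then $X=n\RP^2$ is hyperelliptic, with area $n\ell^2/\Phi(6)$.

Multiply the metric by a continuous factor $\ge1$, depending on the
distance to the preimage of $\partial\Omega$. Take it equal to a large
constant at distance at most $2\ell$, and equal to $1$ at distance at
least $3\ell$. This preserves the conformal class and adds
$O(\sqrt n)$ to the area.

Consider a loop whose new length is less than $\ell$. If it comes
within distance $\ell$ of the preimage of $\partial\Omega$, then it
stays within distance $2\ell$, so it is very short in the original
metric. Since $X$ is glued from boundedly many copies of one piece
around each point, the loop is contractible once the constant is large
enough, independently of $n$. Otherwise the loop lies in the double
cover of the interior of $\Omega$. This is a $\pi_1$-injective
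subsurface of the surface $\Sigma$ of case (2). So the loop is
contractible by Proposition~\ref{sys}.
\end{proof}

These surfaces have $\SR\ge\Phi(6)/n-O(n^{-3/2})$. Their orientable
double covers have genus $g=n-1$ and
$\SR\ge\Phi(6)/(2g)-O(g^{-3/2})$. Smoothing the metrics as before
completes the proofs of Theorems~\ref{hyp} and~\ref{klein}.

\end{document}
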